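\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\unknot}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\near}[1]{\left\lfloor #1\right\rceil}
\newcommand{\bm}{\bar m}

\title{Dehn surgeries, rational homology balls, and Berge's list}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the slopes for which surgery along some knot in $S^3$ bounds a rational homology ball: they are the fractions $\pm m^2/q$ such that $(q,m)$ appears in Berge's list of lens space surgeries. We deduce that a knot with $\nu^+>0$ has only finitely many positive surgeries that bound, over all denominators, unless its invariants $V_i$ belong to an explicit list. For each positive torus knot we classify all but finitely many of the positive rational surgeries that bound, and for the trefoil we characterise all of them.
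\end{abstract}

\maketitle

\section{Introduction}

We say that a rational homology 3--sphere \emph{bounds} if it is the boundary of a smooth rational homology 4--ball. If a Dehn surgery along a knot $K\subset S^3$ bounds, then, up to mirroring, its slope is $m^2/q$ with $m,q$ coprime positive integers. We keep this notation throughout.

For the unknot $\unknot$, the slopes that bound were found by Lisca \cite{Lisca}. Aceto and Golla \cite{AG} proved that for any knot and any fixed $q$ only finitely many $m$ occur, and they classified the positive integral surgeries that bound along the torus knots $T_{a,b}$ with $b\equiv\pm1\pmod a$. Aceto, Golla, Larson and Lecuona \cite{AGLL} extended this classification to all positive torus knots. For non-integral slopes, Lokteva \cite{Lokteva} constructed many surgeries along torus knots that bound, and asked for the complete answer in the case of the trefoil.

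Our first result is the optimal constraint on the slope alone. A \emph{Berge pair} $(q,m)$ records the order of a lens space surgery along a Berge knot and the homology class of the dual knot. These pairs are listed in Definition~\ref{d:berge}.

\begin{thm}\label{t:slopes}
There exists a knot $K$ such that $S^3_{m^2/q}(K)$ bounds if and only if $(q,m)$ is a Berge pair.
\end{thm}

Next, we remove the restriction to a fixed denominator from the finiteness theorem of \cite{AG}. The invariants $V_i$ and $\nu^+$ are recalled in Section~\ref{s:d}. Some hypothesis is needed, since the unknot has a dense set of slopes that bound.

\begin{thm}\label{t:finite}
Let $K$ be a knot with $\nu^+(K)>0$. Only finitely many positive surgeries along $K$ bound, unless $K$ has the same invariants $V_i$ as one of the following:
\begin{itemize}
\item[(a)] a torus knot $T_{a,b}$ with $1<a<b$ and $b\equiv\pm1,\pm2\pmod a$;
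\item[(b)] a non-trivial Berge knot of type VII or VIII;
\item[(c)] the $(2,11)$--cable of $T_{2,3}$.
\end{itemize}
Each of these sequences $\{V_i\}$ is realised by a knot with infinitely many positive surgeries that bound. In all cases, the number of positive slopes that bound and have a given denominator is at most a constant depending only on $\nu^+(K)$.
\end{thm}

For torus knots we can list the slopes.

\begin{thm}\label{t:torus}
Let $a,b>1$ be coprime. For all sufficiently large $q$, the manifold $S^3_{m^2/q}(T_{a,b})$ bounds if and only if, possibly after exchanging $a$ and $b$, one of the following holds for some $k\in\Z$ and $\eps=\pm1$:
\begin{itemize}
\item[(i)] $b\equiv2\eps$ and $k\equiv-1\pmod a$, \ $m=|bk+\eps|$, \ $aq=bk^2+\eps k-\eps$;
\item[(ii)] $b\equiv2\eps$ and $2k\equiv-1\pmod a$, \ $m=|bk-\eps|$, \ $aq=bk^2-\eps k-\eps$;
\item[(iii)] $b\equiv\eps\pmod a$, \ $k\equiv a-1\pmod{2a}$, \ $m=|bk+2\eps|$, \ $aq=bk^2+2\eps k+\eps$;
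\item[(iv)] $b=a+1$, \ $k\equiv a$ or $-b\pmod{ab+\eps}$, \ $m=|k|$, \ $(ab+\eps)q=k^2+k+\eps$;
\item[(v)] $(a,b)=(2,3)$, and either $m=q+1$, or $m=|k|$ and $11q=2k^2+k+1$.
\end{itemize}
In particular, if $a<b$, infinitely many positive surgeries along $T_{a,b}$ bound if and only if $b\equiv\pm1,\pm2\pmod a$.
\end{thm}

For the trefoil no restriction on $q$ is needed, and we answer Lokteva's question.

\begin{thm}\label{t:trefoil}
The manifold $S^3_{m^2/q}(T_{2,3})$ bounds if and only if $(q,m)$ is a Berge pair and the genus $g$ of the corresponding Berge knot satisfies
\[
q-2g<m-\frac qm<q-2g+2 .
\]
\end{thm}

For example, $(11,9)$ corresponds to $T_{2,5}$, so $S^3_{81/11}(T_{2,3})$ bounds. This slope is in none of the families (i)--(v). For torus knots other than the trefoil we do not determine the finite set of such exceptions, and we say nothing new about negative surgeries along positive torus knots.

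Our main external input is Greene's solution of the lens space realisation problem \cite{Greene}. Rasmussen observed that Berge's types I--V reproduce Lisca's list \cite[Section 1.5]{Greene}; Theorem~\ref{t:slopes} extends this correspondence from the unknot to all knots, and from types I--V to the whole list. The closest earlier use of changemakers that we know is Fung's study of integral surgeries rational homology cobordant to lens spaces \cite{Fung}. Through cabling, it is related to the ``only if'' part of Theorem~\ref{t:slopes}, which we prove independently. The torus knots in (a) all occur in \cite[Theorem B]{Lokteva}, where each is shown to have at least one slope that bounds. In (v), the slopes with $m=q+1$ are in \cite{AG}, and part of the other family is in \cite{Lokteva}.

\subsection*{Organisation of the paper}
Sections~\ref{s:lattices} and~\ref{s:d} collect what we need about Berge knots, lattices and correction terms. In Section~\ref{s:rational} we prove Theorem~\ref{t:slopes} and compute the groups of the knots that we construct. Section~\ref{s:large} deals with large denominators. Theorems~\ref{t:finite}, \ref{t:torus} and~\ref{t:trefoil} are proved in Section~\ref{s:torus}.

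\section{Berge knots and linear lattices}\label{s:lattices}

In this section we recall Berge's list and attach a function to each of its entries. We write $\N=\{0,1,2,\dots\}$, and $\near{x}$ for the integer nearest to $x\notin\frac12+\Z$.

\subsection{Berge's list}
We use Rasmussen's tabulation, as in \cite[Section 1.2]{Greene}, shortened by allowing $k$ to be negative.

\begin{defn}\label{d:berge}
We call $(q,m)$ a \emph{Berge pair} if $m\equiv\pm k^{\pm1}\pmod q$ for a non-zero integer $k$ satisfying one of the following, where $d\in\Z$ and $e\geq1$:
\[
\begin{array}{ll}
\text{I, II:} & q=ik\pm1,\ \text{with }\gcd(i,k)=1,\text{ or with }\gcd(i,k)=2\text{ and }i,k\ge4;\\
\text{III:} & q\equiv\pm(2k-1)d\pmod{k^2},\quad k+1=de,\quad e\text{ odd};\\
\text{IV:} & q\equiv\pm(k-1)d\pmod{k^2},\quad 2k+1=de;\\
\text{V:} & q\equiv\pm(k+1)d\pmod{k^2},\quad k+1=de,\quad d\text{ odd};\\
\text{VII, VIII:} & k^2+k\pm1\equiv0\pmod q;\\
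\text{sporadic:} & 11q=2k^2+k+1.
\end{array}
\]
\end{defn}

A knot in a lens space is \emph{simple} if it is the union of two arcs, one in each of the meridian discs of the standard genus-one Heegaard diagram. We use two facts.
\begin{itemize}
\item[(B1)] For each Berge pair there is a unique doubly primitive knot $B\subset S^3$ such that $S^3_q(B)$ is a lens space in which the cores of the two Heegaard solid tori are homologous to $\pm m$ and $\pm m^{-1}$ times the meridian of $B$. The dual knot $B^*$ is simple. See \cite{Berge} and \cite[Sections 1--2]{Greene}.
\item[(B2)] If $(q,k)$ is of one of the types I--V, then $S^3_{k^2/q}(\unknot)$ bounds \cite[Section 1.5]{Greene}.
\end{itemize}

\subsection{Vectors with linear complement}
A lattice is \emph{linear} if it has a basis $v_1,\dots,v_{n-1}$ with $v_i\cdot v_i=a_i\ge2$, $v_i\cdot v_{i+1}=-1$, and all other products zero. We allow the zero lattice.

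Let $w\in\Z^n$ be a primitive vector with $|w|^2=q$ such that $L=w^\perp$ is linear. Then $\det L=q$, and the orthogonal projection $\Z^n\to L^*$ is onto. Let $z,z'\in L^*$ be dual to $v_1$ and $v_{n-1}$, so that $z\cdot z'=1/q$. There are residues $\kappa,\kappa'$ modulo $q$ such that $\frac\kappa qw-z$ and $\frac{\kappa'}qw-z'$ lie in $\Z^n$. The product of these two vectors is an integer, so $\kappa\kappa'\equiv-1\pmod q$. We call $\kappa$ the \emph{class} of $w$.

The vector $w$ is a \emph{changemaker} if its entries are positive and every integer between $0$ and $\sum w_i$ is a sum of some of them. If $w_1=1$, then $\kappa\equiv qz\cdot(1,0,\dots,0)$, which is the residue in \cite[Proposition 2.2]{Greene}.

\begin{thm}[Greene]\label{t:greene}
If a changemaker of norm $q$ has linear complement and class $\kappa$, then $(q,\kappa)$ is a Berge pair. Conversely, each Berge pair $(q,m)$ arises from such a changemaker $w$, of class $\pm m^{\pm1}$, and $\sum w_i=q-2g(B)$.
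\end{thm}

This is \cite[Theorems 1.6 and 1.7]{Greene}, including the determination of the class stated after Theorem 1.7 there. The genus formula is from \cite[Section 3]{Greene2}.

For $t\in q+2\Z$ we define
\[
E(t)=\min\left\{\tfrac18(|c|^2-n)\ \middle|\ c\in(1+2\Z)^n,\ c\cdot w=t\right\}\in\N .
\]
This is an even function, and it vanishes exactly at the numbers $\sum\pm w_i$. For a class $\xi$ of characteristic covectors of $L$ modulo $2L$, let $\delta(\xi)=\min_{c'\in\xi}\frac14(|c'|^2-(n-1))$. The vectors $c$ with $c\cdot w=t$ project onto one such class $\xi_t$. As $t$ runs through $q+2\Z$ modulo $2q$, each class is obtained once. Thus
\begin{equation}\label{e:Edelta}
2E(t)=\frac{t^2}{4q}-\frac14+\delta(\xi_t).
\end{equation}

\begin{lemma}\label{l:rec}
For every integer $h\equiv\pm\kappa^{\pm1}\pmod q$, whenever the left-hand sides are defined,
\begin{equation}\label{e:rec}
E(t+q)-E(t-q)=\frac t2,\qquad E(t+h)-E(t-h)=\near{\frac{ht}{2q}}.
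\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from \eqref{e:Edelta}, as does the second if $q=1$. For $q>1$, we claim that $|\delta(\xi+2z)-\delta(\xi)|<1$ for every $\xi$.

Among the elements of $\xi$ of minimal norm, choose $c'$ with the least sum of coefficients in the basis $\{v_i\}$. Minimality of the norm gives $c'\cdot v_i\le a_i$. Equality would allow us to replace $c'$ by $c'-2v_i$, so $c'\cdot v_i\le a_i-2$. Write $z=\sum z_iv_i$, where $z_i>0$, $z_1=|z|^2$ and $z_{n-1}=1/q$. Adding up the products $z\cdot v_i$ gives $\sum(a_i-2)z_i=1-|z|^2-1/q$. Therefore
\[
\delta(\xi+2z)-\delta(\xi)\le c'\cdot z+|z|^2\le1-1/q .
\]
Since $\delta(-\xi)=\delta(\xi)$, the same inequality applied to $-\xi-2z$ completes the proof of the claim. By symmetry, the claim also holds for $z'$.

One of the vectors $\frac hqw\pm z$, $\frac hqw\pm z'$ is integral, so $\xi_{t+h}$ and $\xi_{t-h}$ differ by $\pm2z$ or $\pm2z'$. By \eqref{e:Edelta}, the integer $E(t+h)-E(t-h)$ differs from $ht/2q$ by less than $1/2$.
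\end{proof}

Since $\gcd(\kappa,q)=1$, the identities \eqref{e:rec} and the condition $\min E=0$ determine $E$. Hence $E$ depends only on $q$ and on the set of residues $\pm\kappa^{\pm1}$. For a Berge pair $(q,m)$ we denote it by $E_{q,m}$. It vanishes exactly for $|t|\le\ell$, where
\[
\ell=\ell(q,m)=q-2g(B).
\]

\begin{lemma}\label{l:ell}
If $m\equiv\pm1\pmod q$, then $\ell=q$. Otherwise $\ell<q/2+2$.
\end{lemma}

\begin{proof}
In the first case take $w=(1,\dots,1)$. In the second, choose $h\equiv\pm m$ with $2\le h\le q/2$. If $\ell\ge h$, then \eqref{e:rec} at $t=\ell-h$ gives $h(\ell-h)<q$. In any case $\ell<h+q/h\le q/2+2$.
\end{proof}

\section{Correction terms in Heegaard Floer homology}\label{s:d}

Let $p,q$ be coprime positive integers. By \cite[Proposition 4.8]{OS}, the correction terms of $S^3_{p/q}(\unknot)$ are the values of a $p$--periodic function $D_{p,q}$ on $\Z$, and
\begin{equation}\label{e:recip}
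D_{p,q}(i)+D_{q,p}(i)=\frac{(2i+1-p-q)^2}{4pq}-\frac14\qquad(0\le i<p+q).
\end{equation}
A knot $K$ has invariants $V_j\in\N$, for $j\ge0$, with $V_j-V_{j+1}\in\{0,1\}$. The least $j$ with $V_j=0$ is $\nu^+(K)$ \cite{HomWu}. By \cite{NiWu}, the correction terms of $S^3_{p/q}(K)$ are
\begin{equation}\label{e:NiWu}
D_{p,q}(i)-2\max\{V_{\lfloor i/q\rfloor},V_{\lceil(p-i)/q\rceil}\}\qquad(0\le i<p).
\end{equation}
If $p=m^2$ and the surgery bounds, at least $m$ of them vanish \cite[Sections 2--3]{AG}.

We set $V_{-j}=V_j+j$, $\nu=\nu^+(K)$, $F=2\nu-1$, and
\[
\Gamma_K=\{\gamma\in\Z\mid V_{\nu-\gamma-1}=V_{\nu-\gamma}+1\}.
\]
This subset of $\N$ contains $0$ and every integer larger than $F$. It determines the sequence $\{V_j\}$, since $V_j=\#\{\gamma\in\Gamma_K\mid\gamma<\nu-j\}$ and $\nu=\#(\N\setminus\Gamma_K)$. For the unknot it is $\N$. For $T_{a,b}$ it is the semigroup $\langle a,b\rangle$, and for the $(2,11)$--cable of $T_{2,3}$ it is $\langle4,6,11\rangle$ \cite{BL}.

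\section{Rational surgeries along arbitrary knots}\label{s:rational}

In this section we prove both directions of Theorem~\ref{t:slopes}, in more precise forms.

\subsection{The obstruction}
Given $K$, $m$ and $q$, we put
\[
\tau(\gamma)=m+(2\gamma-F)\frac qm\qquad(\gamma\in\Z).
\]
Since $m$ and $q$ are coprime, $mq\equiv m+q+1\pmod2$. In particular, $\tau(\gamma)\notin q+2\Z$.

\begin{prop}\label{p:main}
If $S^3_{m^2/q}(K)$ bounds, then $(q,m)$ is a Berge pair, and for every $t\ge0$ in $q+2\Z$
\begin{equation}\label{e:count}
E_{q,m}(t)=\#\{(i,\gamma)\in\N\times\Gamma_K\mid\tau(\gamma)+2im<t\}.
\end{equation}
\end{prop}

\begin{proof}
Let $p=m^2$ and $p/q=[a_0,\dots,a_{n-1}]^-$, with $a_0\ge1$ and $a_i\ge2$ for $i>0$. The surgery is the boundary of a positive definite 2--handlebody whose lattice $\Lambda$ is the chain $v_0,\dots,v_{n-1}$ with these weights. By Donaldson's theorem \cite{Donaldson}, $\Lambda$ embeds in $\Z^n$, with index $m$.

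The lattice $L=\langle v_1,\dots,v_{n-1}\rangle$ has determinant $q$. Its index in its primitive closure divides both $m$ and $q$, so $L=w^\perp$ for a primitive $w$ of norm $q$. For a suitable sign of $w$ we have $v_0=\frac mqw-z$, so $w$ has class $m$. Let $E$ be the function attached to $w$.

\emph{Step 1: comparison with the lens space.} For $i\in\Z$ and $t\in q+2\Z$ let
\[
\widetilde D(i)=\frac{(2i+1-p-q)^2}{4pq}-\frac14-D_{q,p}(i),\qquad i(t)=\frac{mt+p+q-1}2\in\Z .
\]
By \eqref{e:recip}, $\widetilde D=D_{p,q}$ on $[0,p+q)$. So $\widetilde D(i+p)-\widetilde D(i)$ vanishes for $0\le i<q$. This difference increases by $2$ when $i$ increases by $q$, hence it equals $2\lfloor i/q\rfloor$. By Lemma~\ref{l:rec},
\begin{equation}\label{e:step}
E(t+2m)-E(t)=\near{\frac{m(t+m)}{2q}}=\left\lfloor\frac{i(t)}q\right\rfloor .
\end{equation}
Thus $\widetilde D(i(t))-2E(t)$ is $2m$--periodic. By \eqref{e:Edelta} it equals $-D_{q,p}(i(t))-\delta(\xi_t)$, so it is also $2q$--periodic, and hence constant. The numbers $\delta(\xi)$ are the correction terms of the boundary of the plumbing with lattice $L$ \cite[Corollary 1.5]{OSplumbed}, and this boundary is $-S^3_{q/p}(\unknot)$. Summing over a period shows that the constant is zero, that is,
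\[
\widetilde D(i(t))=2E(t).
\]

\emph{Step 2: the vanishing correction terms.} We have
\[
\widetilde D(i(t)+kq)-\widetilde D(i(t))=\frac{k(mt+kq)}{m^2}.
\]
If some prime divides $m$ to a higher power than it divides $k$, this is not an integer. Since $\widetilde D\equiv D_{p,q}\pmod 2$, it follows that the only labels with integral correction term are the $m$ labels $i(t)$ modulo $p$. All the corresponding correction terms of the surgery must therefore vanish. By \eqref{e:NiWu},
\[
E(t)=\max\{V_{\lfloor i/q\rfloor},V_{\lceil(p-i)/q\rceil}\}\qquad\text{for } i=i(t)\in[0,p).
\]
The right-hand side is $V_0$ both for $0\le i<q$ and for $p\le i<p+q$, so \eqref{e:step} extends this identity to $i(t)\in[0,p+q)$.

Let $j(t)=\near{m(m-t)/2q}$. For $0\le t\le m$ the smaller of the two indices above is $j(t)$, so $E(t)=V_{j(t)}$. For $m<t\le2m$, \eqref{e:step} gives $E(t)=E(2m-t)-j(t)=V_{j(t)}$. Finally, $\gamma<\nu-j(t)$ is equivalent to $\tau(\gamma)<t$. Hence
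\begin{equation}\label{e:window}
E(t)=V_{j(t)}=\#\{\gamma\in\Gamma_K\mid\tau(\gamma)<t\}\qquad(0\le t\le2m),
\end{equation}
where the second equality holds for all $t\in q+2\Z$.

\emph{Step 3: the changemaker.} By \eqref{e:step} and evenness, $E$ attains its minimum $0$ in $[0,m]$. So $\tau(0)\ge0$, and \eqref{e:window} is the same as \eqref{e:count} for $t\le2m$. If $t>2m$, then $V_{-j(t)}=V_{j(2m-t)}=0$, and therefore
\[
E(t)-E(t-2m)=-j(t)=V_{j(t)}=\#\{\gamma\in\Gamma_K\mid\tau(\gamma)<t\}.
\]
This proves \eqref{e:count} for $E$ by induction.

In particular, $E$ is non-decreasing for $t\ge0$, so the numbers $\sum\pm w_i$ form an interval in $q+2\Z$. No entry of $w$ is zero, because $L$ has no vector of norm $1$. After changing signs of coordinates, $w$ is a changemaker, and Theorem~\ref{t:greene} applies.
\end{proof}

\begin{cor}\label{c:ineq}
If $S^3_{m^2/q}(K)$ bounds, then
\begin{equation}\label{e:ineq}
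\ell(q,m)<m-(2\nu^+(K)-1)\frac qm<\ell(q,m)+2 .
\end{equation}
If moreover $m<q$, then all the invariants $V_j(K)$ are determined by $(q,m)$.
\end{cor}

\begin{proof}
The middle term is $\tau(0)$, the smallest number counted in \eqref{e:count}. If $m<q$, then $j(t)$ drops by at most $1$ when $t$ increases by $2$. We have $V_{j(t)}=0$ for $t\in\{0,1\}$ and $j(t)\le0$ for $t\ge m$, so \eqref{e:window} determines every $V_j$.
\end{proof}

For $q=1$, \eqref{e:ineq} is \cite[Theorem 5.1]{AG}.

\subsection{The construction}

\begin{lemma}\label{l:core}
Let $K\cup B\subset S^3$ be a link with linking number $\pm m$. If $S^3_q(B)$ is a lens space in which $K$ is the core of a Heegaard solid torus, then $S^3_{m^2/q}(K)$ bounds.
\end{lemma}

\begin{proof}
The exterior of $K$ in $S^3_q(B)$ is a solid torus, so one of its Dehn fillings is $S^1\times S^2$. Let $r$ be its slope in the coordinates of $K\subset S^3$. The linking matrix must be singular, so $r=m^2/q$. Attaching a $q$--framed 2--handle to $S^3_r(K)\times[0,1]$ along $B$ and capping off with $S^1\times D^3$ gives a rational homology ball.
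\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:slopes}]
One direction is Proposition~\ref{p:main}. For the other, take $B$ as in (B1), and a core $K\subset S^3_q(B)$, disjoint from $B^*$, whose linking number with $B$ in $S^3$ is $\pm m$ modulo $q$. Passing $K$ through $B^*$ changes this linking number by $q$, with either sign. So we can make it equal to $\pm m$ and apply Lemma~\ref{l:core}.
\end{proof}

For types VII and VIII, Berge's construction on genus-one fibres gives the knot directly.

\begin{lemma}\label{l:gofk}
Suppose that $M^2+M+\eps=Nq$, with $N,q>0$, $M\neq0$ and $\eps=\pm1$. Let $J$ be the Berge knot of the pair $(N,|M|)$. Then $S^3_{M^2/q}(J)$ bounds.
\end{lemma}

\begin{proof}
The form $Nx^2+(2M+1)xy+qy^2$ has discriminant $-3$ or $5$. It is therefore equivalent to the quadratic Seifert form on the fibre $\Sigma$ of a trefoil or of the figure-eight knot. So there are curves $J,B\subset\Sigma$, meeting once, with surface framings $N$ and $q$, whose two push-off linking numbers are $M$ and $M+1$.

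Write $S^3$ as the union of two handlebodies $\Sigma\times I$, with $B$ on their common boundary. Adding a 2--handle along $B$ turns each of them into a solid torus, whose core is the corresponding push-off of $J$. Lemma~\ref{l:core} applies to the push-off with linking number $M$. Exchanging the roles of $J$ and $B$ shows that $J$ is the knot associated to $(N,|M|)$ in (B1).
\end{proof}

\subsection{Identifying the knot}
Let $\Gamma\subset\N$ have finite complement, let $A>0$ satisfy $\Gamma+A\subset\Gamma$, and let $A'$ be coprime to $A$. The set $\Gamma\setminus(\Gamma+A)$ has one element in each class modulo $A$. Order it cyclically so that $\gamma_{i+1}=\gamma_i+A'-f_iA$ with $f_i\in\Z$, and define
\[
G(\Gamma;A,A')=\langle x,y\mid xy^{f_1}xy^{f_2}\cdots xy^{f_A}\rangle .
\]
The substitution $x\mapsto xy$ shows that this group depends only on $A'$ modulo $A$.

Suppose that also $A'>0$ and $\Gamma+A'\subset\Gamma$. Then the relator records the cycle through $\Gamma\setminus(\Gamma+A+A')$ whose steps are $+A'$ (written $x$) and $-A$ (written $y$). Reversing a relator does not change the isomorphism type of the group, so in this case $G(\Gamma;A,A')\cong G(\Gamma;A',A)$.

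\begin{lemma}\label{l:groups}
The group $G(\langle a,b\rangle;a,A')$ is the group of $T_{a,b}$. If $A,A'\ge2$, then $G(\langle2,3\rangle;A,A')$ is the trefoil group.
\end{lemma}

\begin{proof}
For the first statement we may take $A'=cb$ with $0<c<a$. The elements $\gamma_i$ are $0,b,\dots,(a-1)b$, and $f_i=b(\lfloor(i+1)c/a\rfloor-\lfloor ic/a\rfloor)$ up to cyclic order. The relator is then a primitive word in $x$ and $y^b$ \cite{OZ}, with exponent sums $a$ and $c$. So the group is $\langle u,y\mid u^a=y^b\rangle$.

For the second, the Euclidean algorithm reduces us to $A\ge2$ and $A'=1$. The relator is $xy^{-1}xyx^{A-2}y$. Substituting $y=u^{-1}x^{1-A}$ turns it into a conjugate of $xuxu^{-1}x^{-1}u^{-1}$.
\end{proof}

\begin{prop}\label{p:model}
Let $(q,m)$ be a Berge pair with $2\le m<q$. Write $m\bm=1+qA$ with $0<\bm<q$, and let $A'=m-A$. There is a knot $K_{q,m}$ whose $m^2/q$--surgery bounds, whose set $\Gamma=\Gamma_{K_{q,m}}$ is closed under adding $A$ and $A'$, and whose group is $G(\Gamma;A,A')$.
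\end{prop}

\begin{proof}
\emph{Step 1: a presentation.} Write $S^3_q(B)=U\cup U_0$, where $B^*$ is homologous to $\pm m$ times the core of $U$. Let $D\subset U$ and $D_0\subset U_0$ be the standard meridian discs. Number the points of $\partial D\cap\partial D_0$ along $\partial D$ as $P_i$, $i\in\Z/q$. The simple knot $B^*$ is isotopic to the union of a chord of $D$ and an arc of $\partial D_0$ that visits $P_0,P_u,\dots,P_{mu}$, for some $u$. Push it into $U$, where it has winding number $m$.

Let $K=K_{q,m}$ be the core of $U_0$, regarded as a knot in $S^3$. Its exterior $X$ is an integral surgery on $B^*\subset U$. Its linking number with $B$ is, up to sign, the order of $H_1(U)/[B^*]$, which is $m$. By Lemma~\ref{l:core} the surgery bounds.

Drilling $U$ along the chord gives a genus-two handlebody $H$. The two halves of $D$ are meridian discs of $H$, dual to generators $x,y$. Place $B^*$ on $\partial H$, twisting it around the drilled tube so that $\partial H$ induces the surgery framing. Since $B^*$ runs once over the tube, $X$ is $H$ with a 2--handle attached along $B^*$. Hence
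\[
\pi_1(X)=\langle x,y\mid W_1\cdots W_{m-1}W_m\rangle .
\]
Here $W_j\in\{x,y\}$, for $j<m$, records the half of $D$ containing $P_{ju}$, and $W_m=(xy^{-1})^cx$, for some $c\in\Z$, is read along the tube. Note that $c=-1$ gives $W_m=y$.

Let $0<l<q$ with $l\equiv mu$, and let the $x$--half be the one running from $P_0$ to $P_l$. The relator has exponent sums $N_x$ and $m-N_x$. A parallel copy of $\partial D_0$ has exponent sums $l$ and $q-l$, and it generates $H_1(X)$. So $lm-qN_x=\pm1$. Reversing the numbering and exchanging $x$ and $y$ if necessary, we may assume that the sign is $+$. Then $l=\bm$, $u\equiv\bm^2$ and $N_x=A$, and
\begin{equation}\label{e:letters}
W_j=x\iff(j\bm^2\bmod q)\in[0,\bm)\qquad(0<j<m).
\end{equation}

\emph{Step 2: reading $\Gamma$ from $E$.} Let $E=E_{q,m}$ and $E'(s)=E(s+1)-E(s-1)$, for $s\equiv q+1\pmod 2$. The function $E'$ is odd, non-negative for $s\ge0$, and zero for $|s|\le1$. It satisfies $E'(s+2q)=E'(s)+1$. Hence it takes values in $\{0,1\}$ on $[-1,2q+1]$, and
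\begin{equation}\label{e:lip}
|E'(s+2)-E'(s)|\le1\quad\text{for all }s.
\end{equation}

Let $s(\gamma)\equiv q+1\pmod 2$ be the integer with $|\tau(\gamma)-s(\gamma)|<1$, and let $\phi(\gamma)=E'(s(\gamma))$. If $\gamma\in\Gamma$, then $\phi(\gamma)\ge1$ by \eqref{e:count}. If $\gamma\notin\Gamma$, then $\tau(\gamma)\le\tau(F)<2m-\ell$. As consecutive values of $\tau$ are more than $2$ apart, \eqref{e:count} then gives $\phi(\gamma)=0$ if $s(\gamma)\ge1$, while $\phi(\gamma)\le0$ if $s(\gamma)\le0$. So $\Gamma=\{\phi\ge1\}$. Since $\phi(\gamma+m)=\phi(\gamma)+1$, we get $\Gamma+m\subset\Gamma$ and $\Gamma\setminus(\Gamma+m)=\{\phi=1\}$.

\emph{Step 3: the relator.} The number $\rho(\gamma)=m(\tau(\gamma)-s(\gamma))$ lies in $\{m-1,m-3,\dots,1-m\}$, and $\tau(\gamma+A)=\tau(\gamma)+2\bm-2/m$. So we can choose $\gamma_1$ with $\rho(\gamma_1)=m-1$. Put $\gamma_j=\gamma_1+(j-1)A$ and $s_j=s(\gamma_j)$. Then $s_{j+1}=s_j+2\bm$ for $1\le j<m$, and $s_{m+1}=s_m+2\bm-2$.

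From $\rho(\gamma_1)=m-1$ we get $s_1=m+\bm-1+q\sigma$, where $\sigma$ is an integer with $m\sigma=2\gamma_1-F-A$. The number $A+\bm\sigma$ is odd. Indeed, if $q$ is even, then $m,\bm$ are odd and $\sigma\equiv A+1\pmod 2$. If $q$ is odd, then $\sigma\equiv m+\bm+1$ and $A\equiv m\bm+1\pmod 2$. It follows that
\[
\bm(s_j+\bm+1)\equiv q+1+2j\bm^2\pmod{2q}\qquad(1\le j\le m).
\]
By \eqref{e:rec} with $h=\bm$, if $\bm(s+\bm+1)\equiv q+1+2v\pmod{2q}$, then $E'(s+2\bm)-E'(s)$ is $1$ when $(v\bmod q)\in[0,\bm)$ and $0$ otherwise.

Let $\eta_j=\phi(\gamma_{j+1})-\phi(\gamma_j)$. For $j<m$, comparison with \eqref{e:letters} shows that $\eta_j=1$ if $W_j=x$ and $\eta_j=0$ if $W_j=y$. For $s=s_m$ and $s=s_m-2$ we have $v\equiv\bm$ and $v\equiv0$ respectively, so
\[
\eta_m=E'(s_m+2\bm-2)-E'(s_m+2\bm)=1+E'(s_m-2)-E'(s_m).
\]
By \eqref{e:lip}, $\eta_m\in\{0,1\}$. Moreover, $\sum\eta_j=\phi(\gamma_1+mA)-\phi(\gamma_1)=A=N_x$. This forces $W_m=x$ if $\eta_m=1$, and $W_m=y$ if $\eta_m=0$.

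The numbers $\gamma_j-m(\phi(\gamma_j)-1)$ form a cycle through $\Gamma\setminus(\Gamma+m)$ with steps $A-m\eta_j\in\{A,-A'\}$. Hence $\Gamma$ is closed under adding $A$ and $A'$, and $W_1\cdots W_m$ is the reverse of the relator of $G(\Gamma;A,A')$.
\end{proof}

A knot with the group of a torus knot is that torus knot or its mirror \cite{BZ}, and the mirror of $T_{a,b}$ has $\nu^+=0$. Lemma~\ref{l:groups} therefore gives the following.

\begin{cor}\label{c:identify}
If $\Gamma_{K_{q,m}}=\langle2,3\rangle$, then $K_{q,m}=T_{2,3}$. If $\Gamma_{K_{q,m}}=\langle a,b\rangle$ with $a,b>1$, $a<m$ and $aq\equiv\pm1\pmod m$, then $K_{q,m}=T_{a,b}$.
\end{cor}

\section{Large denominators}\label{s:large}

The goal of this section is the following statement.

\begin{prop}\label{p:large}
For each $\nu\ge1$ there is $q_0$ such that, if $\nu^+(K)=\nu$, $q\ge q_0$ and $S^3_{m^2/q}(K)$ bounds, then one of the following holds:
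\begin{itemize}
\item[(1)] $m=q+1$ and $\Gamma_K=\langle2,3\rangle$;
\item[(2)] $\Gamma_K=\langle a,b\rangle$ for coprime $a,b>1$, and $(m,q)$ is as in \emph{(i)}, \emph{(ii)} or \emph{(iii)} of Theorem~\ref{t:torus};
\item[(3)] $Nq=M^2+M\pm1$ with $M=\pm m$ and $0<N\le4\nu+3$, and $\Gamma_K=\Gamma_J$ for the Berge knot $J$ of the pair $(N,m)$;
\item[(4)] $11q=2k^2+k+1$, and either $m=|k|$ and $\Gamma_K=\langle2,3\rangle$, or $m=|2k+1|$ and $\Gamma_K=\langle4,6,11\rangle$.
\end{itemize}
\end{prop}

\subsection{Comparing two surgeries}
Suppose that $S^3_{m^2/q}(K)$ and $S^3_{k^2/q}(K_0)$ both bound, with $m\equiv\pm k^{\pm1}\pmod q$. Let $F_0=2\nu^+(K_0)-1$ and
\[
\alpha=\frac{|k|m}q,\qquad\beta=\frac m{|k|},\qquad\omega=\frac mq,\qquad\theta=\frac{\alpha-F_0\beta-\alpha\beta+F}2 .
\]

\begin{lemma}\label{l:compare}
When listed in increasing order, the multisets
\[
\{i\alpha\beta+\gamma\mid i\in\N,\ \gamma\in\Gamma_K\}\quad\text{and}\quad\{i\alpha+\gamma_0\beta+\theta\mid i\in\N,\ \gamma_0\in\Gamma_{K_0}\}
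\]
differ termwise by less than $\omega$. In particular $|\theta|<\omega$. If $K_0=\unknot$, this reads
\begin{equation}\label{e:theta}
|2\nu^+(K)-(\alpha-1)(\beta-1)|<2\omega .
\end{equation}
\end{lemma}

\begin{proof}
We have $E_{q,m}=E_{q,|k|}$. So the two multisets counted in \eqref{e:count}, for $K$ and for $K_0$, differ termwise by less than $2$. Now apply the map $t\mapsto(\omega t-\alpha\beta+F)/2$.
\end{proof}

\begin{lemma}\label{l:limit}
Consider a sequence of such pairs of surgeries with $K_0=\unknot$, $q\to\infty$ and $(\alpha,\beta)\to(a,b)$, where $a,b>1$ are real. Then $a,b$ are coprime integers, and $\Gamma_K=\langle a,b\rangle$ for large $q$.
\end{lemma}

\begin{proof}
We have $\omega=\sqrt{\alpha\beta/q}\to0$. By \eqref{e:theta}, eventually $2\nu^+(K)=(a-1)(b-1)$. So $\Gamma_K$ takes finitely many values, and we may assume that it is constant. In the limit, the multisets $\{iab+\gamma\}$ and $\{ia+jb\}$ coincide. Hence the numbers $ia+jb<ab$ are distinct, and they are exactly the elements of $\Gamma_K$ below $ab$. It follows that $a,b$ are coprime integers. Both $\Gamma_K$ and $\langle a,b\rangle$ contain all integers from $(a-1)(b-1)$ on, so they are equal.
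\end{proof}

\begin{lemma}\label{l:sporadic}
Let $11q=2k^2+k+1$ with $|k|$ large, and suppose that $S^3_{m^2/q}(K)$ bounds. If $m=|k|$, then $\Gamma_K=\langle2,3\rangle$. If $m=|2k+1|$, then $\Gamma_K=\langle4,6,11\rangle$.
\end{lemma}

\begin{proof}
Since $k(2k+1)\equiv-1\pmod q$, we can use \eqref{e:rec} once with $h=2k+1$ and twice with $h=k$. This gives
\[
E(s+1)-E(s-1)=\near{\tfrac{(2k+1)(s+2k)}{2q}}-\near{\tfrac{k(s+3k+1)}{2q}}-\near{\tfrac{k(s+k+1)}{2q}}.
\]
Either $k=11j+2$ or $k=11j+3$. Take $s=9j+2$ or $s=9j+3$ accordingly. The three numerators are then
\[
\begin{array}{llll}
31q+8j-1,&21q-6j-3,&10q+5j&\text{if }k=11j+2,\\
31q+12j+1,&21q-4j-3,&10q+7j+1&\text{if }k=11j+3.
\end{array}
\]
So $E(s+1)-E(s-1)$ is the sign of $j$, and $\ell\le\frac9{11}|k|+O(1)$.

On the other hand, the largest entry of a changemaker is at most $(\ell+1)/2$. Hence $q\le\ell(\ell+1)/2$, and $\ell>0.6|k|$ for large $|k|$. If $m=|k|$, then \eqref{e:ineq} says that $F$ is within $O(1/|k|)$ of $\frac{11}2(1-\ell/|k|)$, which lies between $1-o(1)$ and $2.2$. Since $F$ is odd, $F=1$ and $\Gamma_K=\langle2,3\rangle$.

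If $m=|2k+1|$, apply Lemma~\ref{l:compare} with $K_0=K_{q,|k|}$. Then $(\alpha,\beta)\to(11,2)$, $\omega\to0$ and $F_0=1$, so $F=13$. Below $22$, the set $\Gamma_K$ consists of the numbers $11i+2\gamma_0$ with $\gamma_0\in\langle2,3\rangle$. Thus $\Gamma_K=\langle4,6,11\rangle$.
\end{proof}

\subsection{The case analysis}
For types III, IV and V with $|k|\ge2$, write $q=jk^2+\eps Pd$, where $P$ is $2k-1$, $k-1$ and $k+1$ respectively. Note that $Pd>0$. Multiplying by $e$ gives
\begin{equation}\label{e:normal}
\begin{array}{llll}
\text{III:}&eq=b'k^2+\eps k-\eps,&b'=ej+2\eps,&k'=b'k+\eps;\\
\text{IV:}&eq=b'k^2-\eps k-\eps,&b'=ej+2\eps,&k'=b'k-\eps;\\
\text{V:}&eq=b'k^2+2\eps k+\eps,&b'=ej+\eps,&k'=b'k+2\eps.
\end{array}
\end{equation}
Here $k'$ is defined by the last column, and it satisfies $kk'=eq\pm1$. If $e=1$, then $q\equiv\pm1\pmod k$, as in types I and II. If $e>1$, then $b'\neq0$. Observe that (i)--(iii) in Theorem~\ref{t:torus} are exactly these three types with $(e,b')=(a,b)$ and $m=|k'|$.

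\begin{proof}[Proof of Proposition~\ref{p:large}]
Consider a sequence of surgeries that bound, with $\nu^+(K)=\nu$ and $q\to\infty$. It is enough to prove that some subsequence satisfies one of (1)--(4), so we pass to subsequences freely. By \eqref{e:ineq}, $m^2>Fq\geq q$.

If $m\equiv\pm1\pmod q$, then $\ell=q$, and \eqref{e:ineq} gives $q<m<q+2+F$. So $m=q+1$ and $F=1$, which is (1). From now on $m\not\equiv\pm1\pmod q$. Lemma~\ref{l:ell} and \eqref{e:ineq} then give
\begin{equation}\label{e:half}
m\le q/2+O(1).
\end{equation}
We distinguish three cases according to the type of the Berge pair $(q,m)$.

\medskip
\textbf{First case}: types VII and VIII. If $k$ is a root of $x^2+x+\eps$ modulo $q$, then so is $-k-1\equiv\pm k^{-1}$. So $Nq=M^2+M+\eps$ for some $N>0$ and $M=\pm m$. By Lemma~\ref{l:gofk} and Corollary~\ref{c:ineq}, $\Gamma_K=\Gamma_J$. The knot $J$ has a positive lens space surgery, so its genus is $\nu^+(J)=\nu$. Lemma~\ref{l:ell} applied to $(N,m)$ gives $N-2\nu<N/2+2$. This is (3).

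\medskip
\textbf{Second case}: the sporadic type. By \eqref{e:half}, $m$ is $|k|$ or $|2k+1|$, and Lemma~\ref{l:sporadic} gives (4).

\medskip
\textbf{Third case}: types I--V. By (B2), Lemma~\ref{l:compare} applies with $K_0=\unknot$. Inequality \eqref{e:ineq} for the unknot gives $2\le|k|<\ell+2<q/2+4$. We have $\omega\le\frac12+o(1)$, so \eqref{e:theta} shows that $(\alpha-1)(\beta-1)$ is bounded and at least $1-o(1)$. As $\alpha\beta>1$, both $\alpha$ and $\beta$ exceed $1$. In particular $m\ne|k|$. We claim that neither of them tends to $1$.

Suppose that $\alpha\to1$. If $m\equiv\pm k$, then $m=q-|k|$, so both $m$ and $|k|$ are $q/2+O(1)$ and $\alpha\to\infty$. Hence $m\equiv\pm k^{-1}$ and $\alpha=1+1/q$. Then $(\alpha-1)(\beta-1)<\omega/|k|$, and \eqref{e:theta} gives $2\nu<5\omega/2$, a contradiction.

Suppose that $\beta\to1$. Then $m\sim|k|$ and $\alpha\to\infty$, so $q=o(k^2)$. Since $\alpha(\beta-1)=\omega(m-|k|)$, \eqref{e:theta} gives
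\begin{equation}\label{e:degenerate}
2\nu<\omega\,(m-|k|+2).
\end{equation}

If $q=i|k|\pm1$ for some $i$, then $i=o(k)$ and $m\in\{i,q-i,q-|k|\}$. By \eqref{e:half} and $m\sim|k|$, we must have $m=q-|k|$ and $i=2$. So $m-|k|\le1$, contradicting \eqref{e:degenerate}.

Otherwise we are in \eqref{e:normal} with $e>1$. As $b'\ne0$ and $q=o(k^2)$, we have $e\to\infty$. Thus $Pd=o(k^2)$, which forces $j=0$ and $q=Pd$, and $|d|>1$ because $q\not\equiv\pm1\pmod k$. Now $k'$ is $2k+1$, $2k-1$ or $k+2$, and $m\in\{|k'|,q-|k'|,q-|k|\}$. In type III, all three numbers are at least $(2-o(1))|k|$, which is impossible. In types IV and V, $d$ is odd, so $|d|\ge3$ and $\omega\le\frac13+o(1)$. The condition $m\sim|k|$ leaves only $m=|k'|$ in type V, and $m=q-|k'|$ with $|d|=3$ in type IV. In both cases $m-|k|\le2$, again contradicting \eqref{e:degenerate}. This proves the claim.

We may now assume that $(\alpha,\beta)\to(a,b)$ with $a,b>1$. By Lemma~\ref{l:limit}, $a,b$ are coprime integers and $\Gamma_K=\langle a,b\rangle$. Both $m$ and $|k|$ grow like $\sqrt q$, and they are different, so $m\equiv\pm k^{-1}$ and $|k|m=aq\pm1$.

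If $q\equiv\pm1\pmod k$, this gives $a\equiv\pm1\pmod k$, which is false for large $|k|$. So we are in \eqref{e:normal}, and $e\equiv\pm a\pmod k$. If $e\ne a$, then $d$ is bounded and $q=jk^2+O(k)$. This is impossible, because $q/k^2=\beta/\alpha\to b/a\notin\Z$. Therefore $e=a$, and it follows that $b'=b$ and $m=|k'|$. This is (2).
\end{proof}

\section{Rational surgeries on torus knots}\label{s:torus}

In this section we prove the remaining theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{t:trefoil}]
The condition is necessary by Corollary~\ref{c:ineq}. Suppose that it holds.

If $g=0$, then $m\equiv\pm1\pmod q$, and the inequality forces $m=q+1$ or $m=q+2$. The latter requires $q\in\{1,3\}$. The slopes $(q+1)^2/q$, $9$ and $25/3$ all bound, by \cite[Theorem 1.4 and Section 4]{AG}.

If $g>0$, then $m-q/m<q$, so $2\le m<q$. As $2q/m>2$, at most one value of $\nu^+$ satisfies \eqref{e:ineq}. Hence $\nu^+(K_{q,m})=1$, that is, $\Gamma_{K_{q,m}}=\langle2,3\rangle$. By Corollary~\ref{c:identify}, $K_{q,m}=T_{2,3}$.
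\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:torus}]
We first show that the listed surgeries bound when $q$ is large.

In (i)--(iii), $(q,k)$ is of type III, IV or V, and $|k|m=aq\pm1$. So $(q,m)$ is a Berge pair with $2\le m<q$. By (B2), Lemma~\ref{l:limit} applies to the knots $K_{q,m}$, and it gives $\Gamma_{K_{q,m}}=\langle a,b\rangle$. By Corollary~\ref{c:identify}, $K_{q,m}=T_{a,b}$.

In (iv), the Berge knot of the pair $(ab+\eps,m)$ is $T_{a,b}$, because the cores of its lens space surgeries are homologous to $a$ and $b$ times the meridian. Lemma~\ref{l:gofk} applies.

In (v), the first family is covered by Theorem~\ref{t:trefoil}, and the second by Lemma~\ref{l:sporadic} and Corollary~\ref{c:identify}.

Conversely, suppose that the surgery bounds, and apply Proposition~\ref{p:large}. Cases (1), (2) and (4) lead to (i)--(iii) and (v), since $\langle4,6,11\rangle$ is not generated by two elements. In case (3), write $Nq=M^2+M+\eps$ and assume $a<b$. Both $J$ and $T_{a,b}$ have positive lens space surgeries and they have the same invariants $V_i$, so they have the same Alexander polynomial $\Delta$.

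We now use Reidemeister torsion, as in \cite{Kadokami}. Computing the torsion of $S^3_N(J)$ from the surgery description and from the two cores gives
\[
|\Delta(\zeta)(\zeta^M-1)(\zeta^{M+1}-1)|=|\zeta-1|^2
\]
for every $N$--th root of unity $\zeta\ne1$. In particular $\Delta(\zeta)$ has norm $\pm1$. If the order of $\zeta$ were a prime dividing $a$, then $|\Delta(\zeta)|=b\,|\zeta-1|/|\zeta^b-1|$ would contradict this. The same holds with $a$ and $b$ exchanged, so $\gcd(N,ab)=1$, and
\[
|(\zeta^{ab}-1)(\zeta^M-1)(\zeta^{M+1}-1)|=|(\zeta-1)(\zeta^a-1)(\zeta^b-1)| .
\]
By the Franz independence lemma \cite{Turaev}, the triples $\{ab,M,M+1\}$ and $\{1,a,b\}$ agree modulo $N$, up to order and signs. Since $J$ is non-trivial, neither $M$ nor $M+1$ is $\pm1$ modulo $N$. So $ab\equiv\pm1$, and $\{M,M+1\}\equiv\{a,b\}$ up to signs.

The changemaker of $J$ has an entry larger than $1$, so $\ell(N,m)\ge3$. Therefore $N\ge(a-1)(b-1)+3>(ab+1)/2$, and $N=ab\pm1$. The congruence $b\pm a\equiv\pm1\pmod N$ now forces $b=a+1$. As $N$ is odd and coprime to $ab$, we get $M\equiv a$ or $M\equiv-b\pmod N$. Then $ab+\eps\equiv M^2+M+\eps\equiv0\pmod N$, so $N=ab+\eps$. This is (iv).

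For the last sentence of the theorem, recall from \eqref{e:ineq} that each $q$ admits only finitely many $m$. If $a>b>1$ and $b\equiv\pm1,\pm2\pmod a$, then $b\in\{2,a-2,a-1\}$, so $a\equiv1$ or $2\pmod b$. Thus the two orderings of $a,b$ give no further knots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
By \eqref{e:ineq}, the number of slopes with $q<q_0$ that bound is at most a constant depending on $\nu^+(K)$. For $q\ge q_0$, Proposition~\ref{p:large} shows that $\Gamma_K$ is that of a knot in (a), (b) or (c). It also shows that $(m,q)$ lies in one of finitely many families, depending only on $\nu^+(K)$, each of which has at most two members with a given $q$. This proves the first and the last assertion.

The knots in (a) have infinitely many slopes that bound by Theorem~\ref{t:torus}. Those in (b) do by Lemma~\ref{l:gofk}, on letting $M$ vary in its class modulo $N$.

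For (c), consider the knots $K_{q,m}$ with $11q=2k^2+k+1$, $m=|2k+1|$ and $|k|$ large. By Lemma~\ref{l:sporadic}, they all have $\Gamma=\langle4,6,11\rangle$. Since $11q\equiv1\pmod m$, their groups are $G(\Gamma;11,m-11)$, and these fall into finitely many isomorphism classes. Two-generator knots are prime \cite{Norwood}, and prime knots are determined up to mirroring by their groups \cite{GL}. So one knot occurs for infinitely many $k$.
\end{proof}

\end{document}
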